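# The invariants of $\mathfrak{osp}(2|2)$ in positive characteristic and Hamiltonian cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H_k$ be the matrix indexed by the perfect matchings of $k$ points, with entry $1$ if two matchings form a single cycle and $0$ otherwise. We compute its rank modulo $p$ exactly, for every even $k$ and every odd prime $p$. The rank is $r_p^{\,k+o(k)}$, where
$$r_3=1+2\cos\frac{2\pi}{9},\qquad r_p=2+2\cos\frac{\pi}{p}\quad(p\ge5).$$

This rank governs the time $O^*(b^w)$ needed to count Hamiltonian cycles modulo $p$ in graphs of pathwidth $w$. In [CLN] the optimal base $b$ was placed between $3.97$ and $6$, under the Strong Exponential Time Hypothesis (SETH), and its value was left open. We show that it is $2+r_p$, and that modulo $p^e$ with $p\ge5$ it is $4+2\cos(\pi/p^e)$. We also decide Hamiltonicity in graphs of treewidth $w$ in randomized time $O^*((4-\varepsilon)^w)$.

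---

The rank of $H_k$ is $2^{k/2-1}$ modulo $2$ [CKN] and $4^k/\mathrm{poly}(k)$ over $\mathbb Q$ [CLN]. The corresponding optimal bases are $2+\sqrt2$ and $6$ [CKN, BCKN, CLN]. For odd $p$, the best bounds known to us are those of [CLN]: the rank is at most $4^k$ and at least $\Omega(1.97^k)$, or $\Omega(2.15^k)$ for some $p$. For treewidth, the best unconditional algorithm known to us takes time $O^*(4^w)$ [CN+]; a conditional improvement is given in [BKKN].

Our method is taken from Sergeev [S, Lemmas 3.1, 3.2]. He identifies a tensor product of two oppositely induced modules with a module induced from the even part, and obtains its invariants by applying the product of all odd root vectors to invariants of the even part. For $\mathfrak{osp}(2|2)$ this applies to the square of the standard module, and it survives reduction modulo $p$. The use of superdimension $0$ to remove closed loops goes back to [PS].

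## §1. Preliminaries

Throughout, $R$ is $\mathbb F_p$ or the ring $\mathbb Z_p$ of $p$-adic integers. Groups act as algebraic groups, and tensor factors are permuted by the sign rule. The symbol $O^*$ hides factors polynomial in the input size. A graph of width $w$ is always given together with a decomposition of that width.

Let $V$ be a free $R$-supermodule with an even nondegenerate supersymmetric form $\mathrm{ev}$, and let $g\in V\otimes V$ be the inverse tensor. For a perfect matching $\mu$, define $g_\mu\in V^{\otimes k}$ by placing $g$ on each pair. Such tensors are contracted by joining strands, and each closed loop gives a factor $\operatorname{sdim}V$.

Let $\langle f,f'\rangle'\in V\otimes V$ be the contraction of $f,f'\in V^{\otimes k}$ along the places $2,\dots,k$. If $\operatorname{sdim}V=0$ in $R$, then
$$\langle g_\mu,g_\nu\rangle'=H_k(\mu,\nu)\,g.\tag{1.1}$$

**1.1. Theorem** ([HW]). *Let $c(\mu,\nu)$ be the number of cycles of $\mu\cup\nu$. The matrix $(x^{c(\mu,\nu)})$ is diagonalizable over $\mathbb Q$ in a basis independent of $x$. Its eigenvalues are $\prod_{(i,j)\in\lambda}(x+2j-i-1)$, where $\lambda$ runs over the partitions of $k/2$.*

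The matrix $H_k$ is the coefficient of $x$. If $ij\le5$ and $(i,j)\ne(1,1)$, then $2j-i-1\in\{2,4,6,8,-1,-2,-3,-4,1\}$. Hence
$$H_{10}\text{ is invertible modulo every prime }p\ge5.\tag{1.2}$$

Let $U=R^2$ be the standard $SL_2$-module.

**1.2. Theorem** ([DP]). *Over any field, the $SL_2$-invariants of $U^{\otimes2j}$ are spanned by the tensors of matchings, and their dimension is the $j$th Catalan number. In characteristic different from $2$, the tensor invariants of an orthogonal group are also spanned by the tensors of matchings.*

A *tilting module* is a direct summand of a finite sum of modules $U^{\otimes l}$. Let $\chi_i$ be the character of $S^iU$.

**1.3. Theorem** (see [J, Ch. II.E], [BEO, §3]).

a) *A tilting module is determined by its character and is uniquely a sum of indecomposables $T(j)$, $j\ge0$. The character of $T(j)$ is the same for both rings $R$ and is a sum of $\chi_i$ with $i\le j$. For $j<p$ it is $\chi_j$. For $p=3$ the characters of $T(4)$ and $T(6)$ are $\chi_4+\chi_0$ and $\chi_6+\chi_4$.*

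b) *Let $q=p^e$, $e\ge0$. The module $T(q-1)=S^{q-1}U$ is self-dual and has only scalar endomorphisms. Its character divides that of $T(j)$ for $j\ge q-1$.*

c) *Let $\mathcal N_q$ consist of the sums of $T(j)$ with $j\ge q-1$. The $\mathcal N_q$ are exactly the nonzero classes of tilting modules closed under sums, summands and tensoring with $U$.*

For $q>1$, let $d(T)$ be the value of the character of $T$ at $\operatorname{diag}(e^{\pi i/q},e^{-\pi i/q})$. Let $C_j$ be the number of walks of length $2j$ from $1$ to $1$ in $\{1,\dots,p-1\}$ with steps $\pm1$.

**1.4. Lemma.** *There is a constant $c=c(q)$ for which the following hold.*

a) *Every tilting module is $T=Z\oplus N$ with $N\in\mathcal N_q$ and $\operatorname{rk}Z\le c\,d(T)$.*

b) *If $N\in\mathcal N_q$, every composite of $SL_2$-maps $R\to N\to R$ is divisible by $q$.*

c) *For each $l$, some $U^{\otimes l'}$ with $l\le l'\le l+c$ has at least $d(U)^l/c$ summands $T(q/p-1)$.*

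d) *The module $U^{\otimes 2j}$ has exactly $C_j$ trivial summands.*

*Proof.* By 1.3, $d(T(j))$ is positive for $j\le q-2$ and zero otherwise. This gives a).

The composite in b) is the trace of an endomorphism of $N$, hence of an endomorphism of some $T(q-1)\otimes T$. The partial trace over $T$ is a scalar on a module of rank $q$, which proves b).

Evaluating $d$ shows that $T(q/p-1)\otimes U^{\otimes l}$ has $\Omega(d(U)^l)$ summands equal to one $T(j)\in\mathcal N_{q/p}\setminus\mathcal N_q$. By 1.3 c), some $T(j)\otimes U^{\otimes i}$ has the summand $T(q/p-1)$. Only finitely many $j$ occur, so c) follows.

For d), decompose $U^{\otimes 2j}$ modulo $\mathcal N_p$ by the Clebsch–Gordan rule. ∎

## §2. The invariants of $\mathfrak{osp}(2|2)$

In this section $p$ is odd. Put
$$V_{\bar0}=Re_+\oplus Re_-,\quad V_{\bar1}=U=Ru_1\oplus Ru_2,\qquad (e_+,e_-)=(u_1,u_2)=1,\quad(e_\pm,e_\pm)=0.\tag{2.1}$$
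We need the tensors
$$z=e_+\otimes e_-,\quad \bar z=e_-\otimes e_+,\quad\theta=z+\bar z,\quad h=z-\bar z,\quad\omega=u_2\otimes u_1-u_1\otimes u_2.$$
Then $g=\theta+\omega$.

The group $K^\circ=\mathbb G_m\times SL_2$ acts on $V$, with $e_\pm$ of weight $\pm1$ for $\mathbb G_m$. Let $s$ exchange $e_+$ and $e_-$ and fix $U$. We have $\mathfrak{osp}(V)=\mathfrak g_-\oplus\mathfrak g_0\oplus\mathfrak g_+$, where $\mathfrak g_0=\operatorname{Lie}K^\circ$ and $\mathfrak g_\pm$ consists of the anticommuting odd operators
$$X^\pm_u:\quad e_\mp\mapsto u,\qquad u'\mapsto(u',u)e_\pm,\qquad e_\pm\mapsto0\qquad(u,u'\in U).$$

Modules are built from $V$ by sums, tensor products and subquotients. The symbol $G^\circ$ refers to invariance under $K^\circ$ and $\mathfrak g_\pm$. The symbols $K$ and $G$ refer to $K^\circ$ and $G^\circ$ together with $s$. Thus $K=O_2\times SL_2$ and $G=OSp(V)$.

Put $X_\pm=X^\pm_{u_2}X^\pm_{u_1}$, and write $\int y=X_+X_-y$ for a $K^\circ$-invariant $y$. Direct computation gives
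$$X_\pm e_\mp=e_\pm,\qquad X_\pm(e_\mp\otimes e_\mp)=g,\qquad X_+\omega=-2\,e_+\otimes e_+.\tag{2.2}$$
Hence $\int z=\int\bar z=g$ and $\int g=0$. Since $z,\bar z,g$ span $(V\otimes V)^{K^\circ}$, we have
$$\textstyle\int y=\mathrm{ev}(y)\,g\qquad\text{for }y\in(V\otimes V)^{K^\circ}.\tag{2.3}$$

**2.1. Lemma** (cf. [S, Lemmas 3.1, 3.2]).

a) *For each $y\in M^{K^\circ}$ there is a unique $G^\circ$-map $\phi_y:V\otimes V\to M$ with $\phi_y(z)=y$.*

b) *The operator $\int$ commutes with $s$ and, for $k\ge1$, maps $(V^{\otimes k})^{K^\circ}$ onto $(V^{\otimes k})^{G^\circ}$.*

*Proof.* a) For $y\in M$, define $\alpha_y:\Lambda\mathfrak g_+\otimes\Lambda\mathfrak g_-\to M$ by $a\otimes b\mapsto aby$. The vectors $bz$ span $V\otimes e_-$. Moreover, $a(v\otimes e_-)$ equals $\pm v\otimes ae_-$ plus terms whose second factor has smaller $\mathbb G_m$-weight. So $\alpha_z$ is onto, and it is bijective because both ranks are $16$.

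Put $\phi_y=\alpha_y\alpha_z^{-1}$. It commutes with $K^\circ$. For $X\in\mathfrak g_\pm$, the commutation relations rewrite $Xab$ as a sum of products $a'b'$ and of terms ending in $\mathfrak g_0$. The latter kill both $y$ and $z$, so $\phi_y$ commutes with $X$.

b) The vector $\int y=\phi_y(g)$ is $G^\circ$-invariant. Also $X_-X_+z=g$, so $X_-X_+y=\int y$. Hence $\int$ commutes with $s$.

Let $f\in V^{\otimes k}$ be $G^\circ$-invariant. Contraction of $v\otimes v'\otimes f$ along its second and third places is a $G^\circ$-map $\psi:V\otimes V\to V^{\otimes k}$ with $\psi(g)=f$. Therefore $f=\int\psi(z)$. ∎

**2.2. Lemma.** *Let $p\ge5$. For each $y\in M^K$ there is a $G$-map $V^{\otimes4}\to M$ taking $\theta\otimes\theta$ to $y$.*

*Proof.* Consider the relative invariant $P=\int h^{\otimes3}$ (the super Pfaffian, cf. [S, §5]). It satisfies $sP=-P$.

Let $E:e_-\mapsto e_+$ and $F:e_+\mapsto e_-$ act as derivations on tensor powers of $V_{\bar0}$. Let $v$ be a word in $e_\pm$ with three letters $e_+$. By (2.2), $X_-v$ is the sum of $Fv$ and the three tensors obtained by replacing two letters $e_+$ by $\omega$. So the component of $X_+X_-v$ in $V_{\bar0}^{\otimes6}$ is $EFv-6v$. Since $Fh=0$, this component of $P$ is $-6h^{\otimes3}$.

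Contraction with four places of $P$ is a $G^\circ$-map $V^{\otimes4}\to V^{\otimes2}$. The image of $h\otimes h$ is $K^\circ$-invariant and changes sign under $s$. It is therefore a multiple of $h$, namely $-24h$. Further,
$$h_{12}h_{34}=\theta_{14}\theta_{23}-\theta_{13}\theta_{24},\tag{2.4}$$
where subscripts indicate places. Thus some $G^\circ$-map takes $\theta\otimes\theta$ to $h$.

Contraction of the two middle places takes $\theta\otimes\theta$ to $\theta$. Hence some $G^\circ$-map takes it to $z$. Compose this map with $\phi_y$ and average over $\{1,s\}$. ∎

**2.3. Theorem.** *For $p\ge5$, the $G$-invariants of $V^{\otimes k}$ are spanned by the $g_\mu$.*

*Proof.* The invariants over $\mathbb Z_p$ form a saturated sublattice, so by Nakayama's lemma we may take $R=\mathbb F_p$. We may also assume that $k$ is even and positive.

Lemma 2.4 below shows that for $k=10$ the invariants have dimension $945$. This is the number of matchings, and their tensors are independent by (1.1) and (1.2). So the theorem holds for $k=10$.

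In particular, $\int\theta^{\otimes a}$ is a combination of matchings for $a=5$. Contraction gives the same for $1\le a\le4$, and $\int1=0$. By Lemma 2.2 there is a $G$-map $\Delta:V^{\otimes4}\to V^{\otimes6}$ with $\Delta(\theta^{\otimes2})=\theta^{\otimes3}$. It is an invariant with ten places, hence a combination of matchings. The identity
$$\textstyle\int\theta^{\otimes(a+1)}=(\Delta\otimes\mathrm{id})\int\theta^{\otimes a}$$
now settles every $a$.

By Lemma 2.1 b), each $G$-invariant is $\int y$ with $y$ invariant under $K$. By Theorem 1.2, $y$ is a combination of permuted products of $\theta$, $g$ and an even number of factors $h$. Formula (2.4) removes the factors $h$. Finally, $\int(\theta^{\otimes a}\otimes g^{\otimes b})=(\int\theta^{\otimes a})\otimes g^{\otimes b}$. ∎

In characteristic $0$ this is a case of [S, 4.3]. In positive characteristic, such theorems can fail for supergroups [CEKO].

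Now let $R=\mathbb F_p$, and put $I(M)=M^{G^\circ}$ and $J(M)=M^{K^\circ}$. Call a vector of $M$ *null* if all $K^\circ$-invariant linear forms vanish on it. Let $\bar I(M)$ and $\bar J(M)$ be the quotients of $I(M)$ and $J(M)$ by their null vectors. Then $\dim\bar J(M)$ is the number of trivial $K^\circ$-summands of $M$. A superscript $+$ denotes the part fixed by $s$. Set
$$N_n=\sum_{j=0}^{n-1}\binom{2n-2}{2j}\binom{2n-2-2j}{n-1-j}C_j,\qquad \sigma_n=4^{n-1}-\sum_{j=1}^{n-1}4^{n-1-j}C_j.\tag{2.5}$$

**2.4. Lemma.** *We have $\dim\bar I(V^{\otimes2n})^+=\frac12(N_n+\sigma_n)$. With the Catalan numbers in place of the $C_j$, the same formula gives $\dim I(V^{\otimes2n})^+$. For $n=5$ the latter is $\frac12(1764+126)=945$.*

*Proof.* We treat $\bar I$; for $I$, omit the bars. Identify $M\otimes V\otimes V$ with $\operatorname{Hom}(V\otimes V,M)$. The maps $\phi\mapsto\phi(z)$ and $y\mapsto\alpha_y\alpha_z^{-1}$ are $K^\circ$-equivariant on the whole modules, so they preserve null vectors. Lemma 2.1 therefore gives
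$$\bar I(M\otimes V\otimes V)\simeq\bar J(M),\tag{2.6}$$
naturally in the $G^\circ$-module $M$. Take $M=V^{\otimes(2n-2)}$ and split it according to words in $e_+,e_-,U$. Lemma 1.4 d) gives $\dim\bar I(V^{\otimes2n})=N_n$.

The *signature* of an involution is the dimension of its $1$-eigenspace minus that of its $(-1)$-eigenspace. Let $t_n$ be the signature of $s$ on $\bar I(V^{\otimes2n})$. We must show that $t_n=\sigma_n$. Clearly $t_1=1$, so let $n\ge2$.

Let $\tau$ exchange the last two factors. Since $s\tau z=z$, the isomorphism (2.6) takes $s\tau$ to $s$. The only word fixed by $s$ is $U\cdots U$. So $s\tau$ has signature $C_{n-1}$.

The part fixed by $\tau$ is $\bar I(M\otimes S)$, where $S\subset V\otimes V$ is the symmetric square. By (2.6), the functor
$$L\mapsto\bar I(M\otimes L)\simeq\bar J(V^{\otimes(2n-4)}\otimes L)$$
is exact on sequences that split over $K^\circ$. Consider the filtration $Rg\subset\ker(\mathrm{ev}|_S)\subset S$. It splits over $K^\circ$, because the part of $S$ of $\mathbb G_m$-weight $0$ is spanned by the invariants $\theta$ and $\omega$. Its outer factors are trivial.

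The middle factor has no weight $0$. Its parts of positive and of negative weight are therefore $G^\circ$-submodules, and $s$ exchanges them. Thus $s$ has signature $2t_{n-1}$ on $\bar I(M\otimes S)$. This signature is also the average of the signatures of $s$ and $s\tau$ on $\bar I(V^{\otimes 2n})$. Hence $t_n=4t_{n-1}-C_{n-1}$, as required. ∎

## §3. The rank of $H_k$

**3.1. Theorem.** *For $p\ge5$, the rank of $H_{2n}$ modulo $p$ is $\frac12(N_n+\sigma_n)$. It has order $r_p^{2n}/\sqrt n$.*

*Proof.* By Lemma 2.1 and (2.3), $I(V\otimes V)=\mathbb F_p\,g$. Define a form $\beta$ on $I(V^{\otimes2n})$ by $\langle f,f'\rangle'=\beta(f,f')g$. By (1.1) and Theorem 2.3, the desired rank is the rank of $\beta$ on $I(V^{\otimes2n})^+$.

If $y$ is $K^\circ$-invariant, then $\langle f,\int y\rangle'=\int\langle f,y\rangle'$. So (2.3) gives
$$\textstyle\beta(f,\int y)=\mathrm{ev}\langle f,y\rangle'.$$
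The right side is the complete contraction of $f$ with $y$, and every $K^\circ$-invariant linear form arises in this way. Since $\int$ is onto, the radical of $\beta$ consists exactly of the null vectors. The two eigenspaces of $s$ are orthogonal, so Lemma 2.4 gives the formula.

The number $N_n$ counts the nearest-neighbour walks of length $2n-2$ from $(0,1)$ to itself in $\mathbb Z\times\{1,\dots,p-1\}$. Hence
$$N_n=\frac1{\pi p}\sum_{a=1}^{p-1}\sin^2\frac{\pi a}{p}\int_0^{2\pi}\Bigl(2\cos x+2\cos\frac{\pi a}p\Bigr)^{2n-2}dx=\Theta\bigl(r_p^{2n}/\sqrt n\bigr).$$
The remaining term is negligible, since $|\sigma_n|\le n4^n$. ∎

For $p=3$ we use the purely even space $W=T(2)=S^2U$. It is an orthogonal space of dimension $3=0$.

**3.2. Theorem.** *The rank of $H_k$ modulo $3$ is $a_{k-1}$, where*
$$a_1=a_2=1,\qquad a_3=3,\qquad a_l=3a_{l-1}-3a_{l-3}.$$
*It has order $r_3^k$.*

*Proof.* The group $SL_2$ maps onto $SO(W)$, and $O(W)=SO(W)\times\{\pm1\}$. By Theorem 1.2, the $g_\mu$ span $(W^{\otimes k})^{SL_2}$. By (1.1), the rank of $H_k$ is therefore the rank of the composition pairing
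$$\operatorname{Hom}_{SL_2}(W^{\otimes(k-1)},W)\times\operatorname{Hom}_{SL_2}(W,W^{\otimes(k-1)})\to\mathbb F_3.$$
This is the number of summands $W$ in $W^{\otimes(k-1)}$.

Characters show that, modulo $\mathcal N_9$,
$$W\otimes T(2)=T(2)+T(4),\quad W\otimes T(4)=2T(2)+T(6),\quad W\otimes T(6)=T(2)+2T(6).$$
This gives the initial values. The matrix of these rules is primitive, with characteristic polynomial $x^3-3x^2+3$. Its largest root is $r_3$. ∎

The first ranks are as follows.

| $k$ | 4 | 6 | 8 | 10 | 12 |
|---|---|---|---|---|---|
| $p=3$ | 3 | 15 | 90 | 567 | 3618 |
| $p=5$ | 3 | 15 | 105 | 945 | 9890 |
| $p\ge7$ | 3 | 15 | 105 | 945 | 9933 |

The twelfth roots of $3618$ and $9890$ are $1.97\ldots$ and $2.15\ldots$, which agree with the bases of the lower bounds in [CLN].

## §4. Counting Hamiltonian cycles

To a power $m$ of a prime $p$ we attach the following data. In the first two rows $V$ is purely even.

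| $m$ | $R$ | $V$ | $q$ | $b(m)$ |
|---|---|---|---|---|
| $2$ | $\mathbb F_2$ | $U$ | $4$ | $2+\sqrt2$ |
| $3$ | $\mathbb F_3$ | $W$ | $9$ | $3+2\cos(2\pi/9)$ |
| $\ge4$ | $\mathbb Z_p$ | (2.1) | $m$ | $4+2\cos(\pi/m)$ |

Let $Y=R1\oplus V\oplus R\eta$ be the supercommutative algebra with $vv'=(v,v')\eta$ and $V\eta=\eta^2=0$. It is a tilting $SL_2$-module with $d(Y)=b(m)$.

Let $\Gamma$ be a graph with edge weights $x_e$ and two marked vertices $a,a'$. Take the tensor product of one copy of $Y$ for each vertex, and let $g_e$ be $g$ placed at the ends of $e$. Expand
$$\prod_e(1+x_eg_e).\tag{4.1}$$
An edge set contributes $0$ if it has a cycle or a vertex of degree at least $3$. A path contributes $g$ at its ends and $\eta$ at its inner vertices. Consequently, the component of (4.1) with $V$ at $a,a'$ and $\eta$ elsewhere is $\mathcal H\,g$, where $\mathcal H$ is the weighted number of Hamiltonian paths from $a$ to $a'$.

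Take a path or tree decomposition of width $w$, and add $a,a'$ to every bag. Assign one of $w+3$ registers to each vertex, so that vertices in a common bag have different registers. The component above is then computed in $Y^{\otimes(w+3)}$, starting from $1$, by polynomially many operations of three kinds:

1. Multiply by $1+x_eg_e$, once for each edge.
2. When a vertex leaves the bag, apply $\eta\mapsto1$, $R1\oplus V\to0$ to its register.
3. At a branching of the tree, multiply two partial results.

Group the registers into $t=\lceil(w+3)/B\rceil$ blocks of size $B$, padding with unused registers. Write $Y^{\otimes B}=Z\oplus N$ as in Lemma 1.4 a), so that $\operatorname{rk}Z\le c\,b(m)^B$. Let $\Pi$ be the projection onto $Z$. Discarding $N$ amounts to passing to the quotient of the category of tilting modules studied in [BEO].

**4.1. Lemma.** *Applying $\Pi$ to every block, before and after every operation, does not change the coefficient of $g$ in the result if $m=2,3$. For $m\ge4$ it does not change the coefficient of $e_+\otimes e_-$ modulo $m$.*

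*Proof.* Keeping partial results side by side, we may view the computation as a composite of $SL_2$-maps from $R$ to $V\otimes V$, through tensor powers of $Y^{\otimes B}$. Insert the projections one at a time. Each insertion changes the result by a map which factors through a module of $\mathcal N_q$.

For $m\ge4$, apply Lemma 1.4 b). For $m=2,3$, the change corresponds to an endomorphism of $V$ factoring through $\mathcal N_q$. This endomorphism is a scalar, and it is zero because $V\notin\mathcal N_q$. ∎

For $m=2,3$ the proof also applies with weights in an extension field.

**4.2. Theorem.** *For each prime power $m$ and each $\varepsilon>0$, Hamiltonian cycles in graphs of pathwidth $w$ can be counted modulo $m$ in deterministic time $O^*((b(m)+\varepsilon)^w)$.*

*Proof.* Fix a vertex $v$. The number of Hamiltonian cycles is the sum, over unordered pairs of neighbours of $v$, of the numbers of Hamiltonian paths joining them in $\Gamma-v$.

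By Lemma 4.1, each summand can be computed in $Z^{\otimes t}$ modulo $m$. Operations of the third kind do not occur. The others act on at most two blocks, up to the signs of the sign rule, so each costs $O^*((\operatorname{rk}Z)^t)$. Choose $B$ with $c^{1/B}b(m)<b(m)+\varepsilon$. ∎

## §5. The lower bound

Let $m$ be $3$ or a power of a prime $p\ge5$. For $m=3$ put $G=O(W)$.

We use SETH in its randomized form. By [CIKP], it implies that for every $\gamma>0$ there is a $\kappa$ with the following property: no bounded-error algorithm decides $\kappa$-SAT with $n$ variables in time $O^*(2^{(1-\gamma)n})$, even for formulas with at most one satisfying assignment.

A *circuit* is a sequence of *gates* $Y^{\otimes i}\to Y^{\otimes j}$. Each gate consumes $i$ of the wires present and creates $j$ new ones. Initially there are no wires. The *width* is the largest number of wires present at one time.

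**5.1. Lemma.** *Fix a finite set of $G$-equivariant gates. Suppose that a circuit of width $w$ in these gates has value $x\,g\in Y\otimes Y$. Then one can construct in polynomial time a graph of pathwidth $w+O(1)$ whose number of Hamiltonian cycles is $x$ modulo $m$.*

*Proof.* The coefficient of $\eta$ in a product is a nondegenerate form on $Y$. It turns gates into invariant tensors, and composition into contraction. By Theorems 1.2 and 2.3, each gate is a combination of *patterns*. A pattern matches some of the wires by copies of $g$ and labels each remaining wire by $1$ or $\eta$. Modulo $m$, write each gate as the sum of a nonempty list of patterns, with repetitions allowed.

Let there be $L$ gates. Take one vertex for each wire, and further vertices $c_1,c_1',\dots,c_L,c_L',c_{L+1}$. Join $c_1$ to one final wire and $c_{L+1}$ to the other. Suppose that gate $i$ has $l$ patterns, and add the following edges.

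- For the $j$th pattern, add a set $E_j$ of new edges. It consists of the matching and a path from $c_i$ to $c_i'$ through the wires labelled $\eta$.
- Join $c_i'$ to $c_{i+1}$ by a chain of $l+1$ bundles of parallel edges, with new inner vertices. The first bundle is $\{f_1,\dots,f_l\}$, and the others are $\{n_j,n_j'\}$.

A Hamiltonian cycle uses exactly one edge of each bundle. Require it also to use exactly one edge of each pair $\{f_j,n_j\}$, and of each pair $\{n_j,e\}$ with $e\in E_j$. It then uses one complete set $E_j$ for each gate and no edge of the other sets.

A choice of patterns gives a Hamiltonian cycle precisely when every wire has degree $2$ and the matchings close no separate loop. These are exactly the choices which contribute $g$ to the value of the circuit. Their number is $x$ modulo $m$.

It remains to enforce that exactly one of two edges is used. We take the exclusive-or gadget of [GJT]. Subdivide the two edges by $a_1,\dots,a_4$ and $b_1,\dots,b_4$, and join each $a_i$ to $b_i$ by a path of length two. These four paths are forced. So on each subdivided edge a Hamiltonian cycle uses either segments $1,3,5$ or segments $2,4$.

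Equal choices on the two edges close a short cycle. Opposite choices give one path through all the new vertices, joining the ends of one of the original edges. The constraint is thus enforced with no change in the count. In later constraints, the first segment stands for the original edge.

Each gate contributes $O(1)$ vertices. As its bag, take these vertices, the wires present just before and just after it, and $c_1$. ∎

**5.2. Lemma.** *For $p\ge5$, Lemma 5.1 also holds for circuits with $K$-equivariant gates, no final wires, and value $x\in R$.*

*Proof.* Let $\phi:M\to M'$ be a gate. Apply Lemma 2.2 to the module $\operatorname{Hom}(M,V^{\otimes4}\otimes M')$. It gives a $G$-map $V^{\otimes4}\otimes M\to V^{\otimes4}\otimes M'$ with
$$\theta^{\otimes2}\otimes y\mapsto\theta^{\otimes2}\otimes\phi(y).$$
Add four wires and replace every gate in this way. The composite is a $G$-map which multiplies $\theta^{\otimes2}$ by $x$. Hence it also multiplies $\int\theta^{\otimes2}$ by $x$.

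Begin the circuit by creating $\frac12\int\theta^{\otimes2}$, and end it by contracting the two middle wires. The value is $\frac x2\int\theta=x\,g$. ∎

**5.3. Theorem.** *Let $m$ be $3$ or a power of a prime $p\ge5$. Under SETH, for no $\varepsilon>0$ can Hamiltonian cycles in graphs of pathwidth $w$ be counted modulo $m$ in time $O^*((b(m)-\varepsilon)^w)$.*

*Proof.* Let first $p\ge5$, and put $S=T(m/p-1)$. As a $K$-module, $Y=R^2\oplus V_{\bar0}\oplus U$. For even $j>0$, the module $V_{\bar0}^{\otimes j}$ has $\frac12\binom j{j/2}$ trivial $K$-summands.

Choose $j_0+j_1+j_2=B$ in the proportion $2:2:d(U)$ up to bounded errors, with $j_1$ even and $j_2$ supplied by Lemma 1.4 c). Consider the part of $Y^{\otimes B}$ with these numbers of factors $R^2$, $V_{\bar0}$ and $U$. It has at least
$$\binom B{j_0,j_1,j_2}\frac{2^{j_0}\,2^{j_1}\,d(U)^{j_2}}{\mathrm{poly}(B)}=\frac{b(m)^B}{\mathrm{poly}(B)}$$
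summands $S$. So we can fix $B$ and $\ell$ such that $S\otimes R^{2^\ell}$ is a $K$-summand of $Y^{\otimes B}$ and $2^\ell>(b(m)-\varepsilon)^B$.

Take a $\kappa$-CNF with $n$ variables and $A\le1$ satisfying assignments. As in [LMS], divide the variables into groups of $\ell$. Add variables forced to be true so that the number $t$ of groups is even. Give each group a block of $B$ wires, and identify its assignments with the basis of $R^{2^\ell}$. Form the following circuit.

1. Create the blocks in pairs $(1,2),(3,4),\dots$, with the canonical invariant in $S\otimes S$ and the sum of all assignments in each $R^{2^\ell}$.
2. For each clause, project the at most $\kappa$ blocks involved onto the assignments which satisfy it.
3. Remove the blocks in pairs $(2,3),\dots,(t,1)$, contracting the factors $S$ and summing the coordinates in each $R^{2^\ell}$.

All gates are $K$-equivariant and belong to a finite set. The factors $S$ form a single loop, so the value is $\pm(m/p)A$. Its residue modulo $m$ determines $A$.

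Lemma 5.2 gives a graph of pathwidth $Bn/\ell+O(1)$. The supposed algorithm would decide the formula in time $O^*((b(m)-\varepsilon)^{Bn/\ell})$. This is $O^*(2^{(1-\gamma)n})$ with $\gamma>0$ independent of $\kappa$, contrary to SETH.

For $m=3$ take $S=W$. By the proof of Theorem 3.2, $Y^{\otimes B}$ has
$$\sum_{l\text{ odd}}\binom Bl2^{B-l}a_l=\Omega(b(3)^B)$$
summands $W$ as a $G$-module. Use the same circuit, but leave the last two factors $W$ uncontracted. Its value is $A\,g$, and Lemma 5.1 applies. ∎

**Remark.** For prime $m$, Theorem 5.3 also follows from §3 and the reduction of [CLN]. The function $b$ is increasing. So, by the Chinese remainder theorem, Theorem 4.2 applies to any modulus, with $m$ its largest prime power divisor. Every fixed modulus therefore admits a base smaller than $6$. We do not prove optimality when $m=2^e$ or $3^e$ with $e\ge2$.

## §6. Graphs of bounded treewidth

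A tensor $\mathsf T$ *degenerates* to $\mathsf T'$ if a linear substitution, with coefficients rational in $\lambda$, turns it into $\mathsf T'+O(\lambda)$. Put
$$\langle r\rangle=\sum_{i\le r}x_iy_iz_i,\qquad \mathsf D_n=z\sum_{i\le n}x_iy_i.$$

We use Strassen's theorem [St]. The asymptotic rank $\lim_t\operatorname{rank}(\mathsf T^{\otimes t})^{1/t}$ is the maximum of $F(\mathsf T)$ over all *spectral points* $F$. These are the nonnegative functions on tensors which are additive for $\oplus$, multiplicative for $\otimes$, monotone under degeneration, and satisfy $F(\langle r\rangle)=r$.

The next lemma is a speedup of the kind found in [CW] and [St] and developed in [AL]. We include a proof.

**6.1. Lemma.** *If $\langle r\rangle$ degenerates to an $n\times n\times n$ tensor $\mathsf T$ and $r>2n$, then the asymptotic rank of $\mathsf T$ is less than $r$.*

*Proof.* Write $\sum_{i\le r}a_i(x)b_i(y)c_i(z)=\mathsf T+O(\lambda)$. The bilinear form $\sum_{i\le r}a_ib_i$ has rank at most $n$. So we can append $n$ further forms to each list to obtain vectors $a(x)$, $b(y)$ of length $r+n$ with $a(x)\cdot b(y)=0$.

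The dot product between $(\operatorname{im}b)^\perp$ and $(\operatorname{im}a)^\perp$ has rank at least $r-n$. Choose linear maps $a'$, $b'$ from an $(r-n)$-dimensional space to these two spaces, with $a'(x')\cdot b'(y')=x'\cdot y'$. In $\langle r\rangle\oplus\mathsf D_n$, substitute
$$a(x)+\lambda^La'(x'),\qquad b(y)+\lambda^Lb'(y')$$
for the first two groups of variables. Substitute $c_i(z)+\lambda^{-2L}z'$ for $z_i$, and $\lambda^{-2L}z'$ for the remaining variable. For large $L$ the result is $\mathsf T\oplus\mathsf D_{r-n}+O(\lambda)$.

Let $F$ attain the asymptotic rank of $\mathsf T$. The function $j\mapsto F(\mathsf D_j)$ is multiplicative and monotone, so it equals $j^\alpha$. The product of the three rotations of $\mathsf D_j$ is the tensor of $j\times j$ matrix multiplication, which restricts to $\langle j\rangle$. So one of the three exponents is positive. The hypothesis is symmetric in the three groups of variables, and we may assume $\alpha>0$. Then $F(\mathsf T)\le r+n^\alpha-(r-n)^\alpha<r$. ∎

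**6.2. Theorem.** *There is an $\varepsilon>0$ such that Hamiltonicity of graphs of treewidth $w$ can be decided with one-sided error in time $O^*((4-\varepsilon)^w)$. The parity of the number of Hamiltonian cycles can be found deterministically in the same time.*

*Proof.* Use §4 with $m=2$. Then $Y=\mathbb F_2[x,y]/(x^2,y^2)$. It is the fibre at $\lambda=0$ of the algebra with relations $x^2=\lambda x$ and $y^2=\lambda y$, which over $\mathbb F_2(\lambda)$ is a product of four copies of the field. Hence $\langle4^B\rangle$ degenerates to the tensor $\mathsf T$ of the map
$$Z\times Z\to Z,\qquad (y,y')\mapsto\Pi(yy').$$

Fix $B$ with $2\dim Z<4^B$. This is possible because $\dim Z\le c(2+\sqrt2)^B$. By Lemma 6.1, there are $t_0$ and $\rho$ with $\dim Z<\rho<4^B$ and $\operatorname{rank}(\mathsf T^{\otimes t_0})\le\rho^{t_0}$.

An operation of the third kind is an evaluation of $\mathsf T^{\otimes t}$. Applying the fixed decomposition of $\mathsf T^{\otimes t_0}$ recursively, we perform it in time $O^*(\rho^t)$. The other operations cost less. Thus $\mathcal H$ is computed in time $O^*(\rho^{w/B})$, where $\rho^{1/B}<4$.

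Weights $x_e=1$ give the parity, as in Theorem 4.2. As a polynomial in the $x_e$, the quantity $\mathcal H$ is nonzero exactly when a Hamiltonian path from $a$ to $a'$ exists. Choose the weights at random in a field of characteristic $2$ with at least twice as many elements as $\Gamma$ has vertices. The Schwartz–Zippel lemma completes the proof. ∎

## References

[AL] J. Alman, B. Li, *Asymptotic rank speedup theorems, revisited*, preprint, 2026.

[BCKN] H. Bodlaender, M. Cygan, S. Kratsch, J. Nederlof, *Deterministic single exponential time algorithms for connectivity problems parameterized by treewidth*, Inform. and Comput. 243 (2015).

[BEO] D. Benson, P. Etingof, V. Ostrik, *New incompressible symmetric tensor categories in positive characteristic*, Duke Math. J. 172 (2023).

[BKKN] A. Björklund, P. Kaski, T. Koana, J. Nederlof, *Kronecker scaling of tensors with applications to arithmetic circuits and algorithms*, preprint, 2025.

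[CEKO] K. Coulembier, P. Etingof, A. Kleshchev, V. Ostrik, *Super invariant theory in positive characteristic*, Eur. J. Math. 9 (2023).

[CIKP] C. Calabro, R. Impagliazzo, V. Kabanets, R. Paturi, *The complexity of Unique k-SAT: an isolation lemma for k-CNFs*, J. Comput. System Sci. 74 (2008).

[CKN] M. Cygan, S. Kratsch, J. Nederlof, *Fast Hamiltonicity checking via bases of perfect matchings*, J. ACM 65 (2018).

[CLN] R. Curticapean, N. Lindzey, J. Nederlof, *A tight lower bound for counting Hamiltonian cycles via matrix rank*, SODA 2018.

[CN+] M. Cygan, J. Nederlof, M. Pilipczuk, M. Pilipczuk, J. van Rooij, J. Wojtaszczyk, *Solving connectivity problems parameterized by treewidth in single exponential time*, FOCS 2011.

[CW] D. Coppersmith, S. Winograd, *On the asymptotic complexity of matrix multiplication*, SIAM J. Comput. 11 (1982).

[DP] C. De Concini, C. Procesi, *A characteristic free approach to invariant theory*, Adv. Math. 21 (1976).

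[GJT] M. Garey, D. Johnson, R. Tarjan, *The planar Hamiltonian circuit problem is NP-complete*, SIAM J. Comput. 5 (1976).

[HW] P. Hanlon, D. Wales, *On the decomposition of Brauer's centralizer algebras*, J. Algebra 121 (1989).

[J] J. C. Jantzen, *Representations of algebraic groups*, 2nd ed., AMS, 2003.

[LMS] D. Lokshtanov, D. Marx, S. Saurabh, *Known algorithms on graphs of bounded treewidth are probably optimal*, SODA 2011.

[PS] G. Parisi, N. Sourlas, *Self avoiding walk and supersymmetry*, J. Physique Lett. 41 (1980).

[S] A. Sergeev, *An analog of the classical invariant theory for Lie superalgebras. II*, Michigan Math. J. 49 (2001).

[St] V. Strassen, *The asymptotic spectrum of tensors*, J. Reine Angew. Math. 384 (1988).
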